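\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{exa}{Example}[section]

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\H{\mathbb H}
\def\P{\mathbb P}
\def\tr{\operatorname{tr}}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\wt{\widetilde}

\begin{document}

\title{Napoleon without mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A symmetry of order three in a tiling of a horosphere can hold the shape of a
cusp fixed while Dehn surgery is performed elsewhere. We use this to construct
hyperbolic knots in $S^3$ whose complements have hidden symmetries but contain
no immersed totally geodesic surface of finite area. This answers a question of
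DeBlois, Gharagozlou and Hoffman. The surfaces are excluded by showing that they
can occur throughout a generic sequence of twisting surgeries only as an
{\em isolation phenomenon}.
\end{abstract}

\maketitle

\section{Isolated surfaces}
\subsection{Definition}

Put $G=PSL(2,\C)$ and $H=PSL(2,\R)$. Let $O=\H^3/\Gamma$ be an orientable
hyperbolic orbifold of finite volume, and select torus cusps $c_1,\dots,c_m$.
The small deformations of $\Gamma$ that leave the other cusps complete fill a
neighborhood of the complete character $\chi_0$ in an irreducible variety $X$ of
characters. A {\em geodesic surface} is the image in $O$ of a plane invariant
under a subgroup $\Delta<\Gamma$ which is conjugate to a lattice in $H$. It is
immersed, has finite area, and may be closed or cusped. We adapt a notion
introduced for cusps by Neumann and Reid \cite{NR93}.

\begin{defn}
A geodesic surface is {\em isolated} from $c_1,\dots,c_m$ if $\tr^2\gamma$ is
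constant on $X$ for every $\gamma\in\Delta$.
\end{defn}

A {\em hidden symmetry} of a manifold is an isometry between finite covers which
is not a lift of an isometry of the manifold. The knot complements with hidden
symmetries listed in \cite{DGH} are those of the figure eight knot, the two
dodecahedral knots, and four knots discovered there. Each covers a reflection
orbifold and contains a closed geodesic surface. DeBlois, Gharagozlou and Hoffman
ask whether every hyperbolic knot complement with hidden symmetries contains such
a surface \cite[Question 8.8]{DGH}. The answer is no, even if cusped surfaces are
allowed.

\begin{thm}\label{main}
There are infinitely many hyperbolic knots in $S^3$ whose complements have hidden
symmetries and contain no geodesic surface. In particular, none of these
complements covers a reflection orbifold.
\end{thm}

A non-arithmetic manifold has only finitely many geodesic surfaces
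(\cite{BFMS}, and \cite{MM} in the closed case), but these theorems do not say
when there are none. The methods of \cite{C06} and \cite{LP} for excluding
surfaces from knot complements use trace fields of odd degree or real places. The
trace field of a knot with hidden symmetries contains an imaginary quadratic
field \cite{NR92}, so neither is available.

\subsection{Forced symmetry}

In \cite{C01}, Calegari deduces from Napoleon's theorem that a certain tiling
keeps the symmetry group $\mathsf S(3,3,3)$ however its tiles are deformed. A
cusp tiled in this way keeps its shape under surgery on another cusp. His example
covers an orbifold with $(3,3,3)$ cusps.

In \S 2 we force the same symmetry on the cusp of the figure eight knot, by doing
all surgeries in a quotient orbifold with a $(3,3,3)$ cusp. The rotations of the
tiling then survive as hidden symmetries. We arrange that the surgeries return
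$S^3$ upstairs, and that they hold the cusp fixed without holding any geodesic
surface fixed. The link between isolation and hidden symmetries is due to
Chesebro, DeBlois and Mondal \cite{CDM}, who used it as an obstruction and
expected that no such family of bounded volume would exist. Here the family is a
tool for Theorem~\ref{main}.

We also use the principle by which Napoleon's theorem is proved in \cite{C01}: a
holomorphic quantity which is constant for real values of the parameters is
constant.

\subsection{Twisting}

Choose a basis $\mu_j,\lambda_j$ of $\pi_1(c_j)$, with complex lengths $u_j,v_j$,
and put
$$t_j=\tr^2\lambda_j-2=e^{v_j}+e^{-v_j}.$$
We need Thurston's Dehn surgery theorem in the following form (see \cite{NZ},
\cite{DM} and \cite[Appendix B]{BP}). The variety $X$ is defined over a number
field and is smooth at $\chi_0$, where $t=(t_1,\dots,t_m)$ is a system of local
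coordinates. Near $\chi_0$ we have $u_j=\tau_jv_j$, with $\tau_j$ holomorphic and
$\tau_j(\chi_0)\notin\R$. For $n\in\Z^m$ with all $|n_j|$ large, filling along
the slopes $\mu_j+n_j\lambda_j$ gives a hyperbolic orbifold $O(n)$. Its character
lies on $X$ and satisfies
\begin{equation}\label{fill}
v_j=\frac{2\pi i}{n_j+\tau_j}.
\end{equation}
As $\min|n_j|\to\infty$, the holonomy groups converge algebraically and
geometrically to $\Gamma$.

\begin{defn}
A sequence $n(k)$ with $\min_j|n_j(k)|\to\infty$ is {\em generic} if, for each
nonzero $(a,b)\in\Z^{2m}$, the relation $\sum(a_jv_j+b_j\bar v_j)=0$ holds for
only finitely many of the $O(n(k))$.
\end{defn}

This excludes, for instance, mirror image fillings on the two halves of a double.

\begin{thm}\label{persist}
Let $n(k)$ be generic. If every $O(n(k))$ contains a geodesic surface, then $O$
contains an isolated geodesic surface.
\end{thm}

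No bound on the areas of the surfaces is assumed. When $m=1$, every sequence is
generic by (\ref{fill}). Since an isolated surface survives in all long fillings,
it follows that geodesic surfaces occur either in finitely many of the $O(n)$, or
in all but finitely many.

\subsection{Galois conjugates}

Write $\chi_k$ for the character of $O(n(k))$, and $h$ for the logarithmic Weil
height. Heights were brought into the study of Dehn filling by Jeon \cite{Je}. We
use two theorems on points of small height.

\begin{itemize}
\item (Zhang \cite{Zh}.) On a proper subvariety of $\mathbb G_m^d$ over
$\overline\Q$, the points of sufficiently small height lie in finitely many
proper algebraic subgroups.
\item (Yuan \cite[Theorem 3.1]{Yu}.) Let a projective variety over a number field
carry an ample line bundle with a semipositive adelic metric. Suppose a sequence
of algebraic points has no infinite subsequence in a proper subvariety, and that
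its heights tend to the height of the variety. Then at each archimedean place the
Galois orbits equidistribute with respect to the normalized top power of the
curvature.
\end{itemize}

\begin{lem}\label{galois}
Let $n(k)$ be generic, and let $\chi\in X$ be close to $\chi_0$ with
$t(\chi)\in[-2,2]^m$. There are field automorphisms $\sigma_k$ of $\C$ such that
$$\sigma_k(\chi_k)\to\chi\qquad\text{and}\qquad\sigma_k(\bar\chi_k)\to\bar\chi_0.$$
\end{lem}

\begin{proof}
Let $Y$ be the normalization of $(\P^1)^m$ in the function field of $X$, so that
$t:Y\to(\P^1)^m$ is finite. The Zariski open set $X^\circ$ on which $X$ is smooth
and $t$ is \'etale embeds in $Y$. It contains $\chi_0$, $\chi$, and $\chi_k$ for
large $k$. The $\chi_k$ are algebraic, by Mostow rigidity.

Put $L_j=e^{v_j}$. At $\chi_k$ we have $\tr^2\mu_j-2=L_j^{n_j}+L_j^{-n_j}$, and
in general $h(z+z^{-1})=2h(z)+O(1)$. The function $\sum h(t_j)$ is an ample
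height on $Y$, so it bounds linearly the height of any regular function on
$X^\circ$. Thus at $\chi_k$
$$\sum_j|n_j|\,h(L_j)\le C\Big(1+\sum_jh(L_j)\Big)$$
with $C$ independent of $k$. Hence $h(\bar L_j)=h(L_j)\to0$.

Consider the points $(\chi_k,\bar\chi_k)$ of $Y\times\bar Y$, where $\bar Y$ is
the complex conjugate variety. If infinitely many lay on a proper subvariety,
Zhang's theorem would give a nontrivial relation
$\prod L_j^{a_j}\bar L_j^{b_j}=1$ for infinitely many $k$. Since $v_j\to0$, this
would contradict genericity.

Give $\mathcal O(1)$ on $\P^1$ the canonical metric of the map $z\mapsto z^2-2$.
It is semipositive, the height of $L+L^{-1}$ is $2h(L)$, and the curvature has
support $[-2,2]$. Pull back the product of $2m$ copies under the finite map
$Y\times\bar Y\to(\P^1)^{2m}$. The result is ample and semipositive, and
$Y\times\bar Y$ has height zero by the projection formula. So Yuan's theorem
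applies. Over the \'etale locus the limit measure is locally a multiple of the
product measure on $[-2,2]^{2m}$, and its support therefore contains
$(\chi,\bar\chi_0)$. Choose Galois conjugates tending to this point, and extend
the automorphisms to $\C$.
\end{proof}

\subsection{Circles}

Following Margulis and Mohammadi \cite{MM} and Bader, Fisher, Miller and Stover
\cite{BFMS}, we record geodesic surfaces by invariant measures on a flat bundle.
In those papers the lattice is fixed, whereas here it varies with the surface.
The next lemma is an easy instance of their superrigidity arguments.

Let $\P^3$ be the projective space of $2\times2$ complex matrices. Let $G_0$ be
either $G$, acting on the sphere $S_0=\P^1$, or a conjugate of $H$, acting on its
invariant circle $S_0$. Let $\mathcal C$ be the space $G/H$ of oriented circles
in the first case, and $\{S_0\}$ in the second. ``Almost every'' refers to
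Lebesgue measure.

\begin{lem}\label{circles}
Let $\Gamma_0<G_0$ be a lattice and $\rho:\Gamma_0\to G$ a non-elementary
representation. Let $\Gamma_0$ act on $\P^3$ by
$Z\mapsto\rho(\gamma)Z\bar\gamma^{-1}$. If there is an equivariant measurable
family of probability measures $\nu_C$ on $\P^3$, indexed by $C\in\mathcal C$,
then $\rho$ is conjugate to the inclusion or to its complex conjugate.
\end{lem}

\begin{proof}
The triples $(C,p,q)$, with $C\in\mathcal C$ and $p\ne q$ on $C$, form a
homogeneous space $G_0/D$ with $D$ noncompact. We claim that a
$\rho$-equivariant family of probability measures on $\P^1$ indexed by $G_0/D$
is almost everywhere supported on at most two points.

Otherwise, restrict the cube of each measure to the space of distinct triples,
which is a copy of $G$. Convolve on the right with a bump function and take the
square root. This gives a nonzero bounded equivariant map $G_0/D\to L^2(G)$, that
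is, a $D$-invariant vector in the representation of $G_0$ induced from $L^2(G)$.
By the Howe--Moore theorem the vector is $G_0$-invariant. So $\rho(\Gamma_0)$
fixes a nonzero vector of $L^2(G)$ and is bounded. This contradiction proves the
claim.

By amenability there is an equivariant family of probability measures $\eta_p$ on
$\P^1$, for $p\in S_0$ \cite[4.3.9]{Zi}. Apply the claim to
$(\eta_p+\eta_q)/2$. If $\eta_p$ had two atoms, its support would be essentially
constant and $\rho$ would be elementary. So $\eta_p$ is a point mass at some
$\xi(p)$. The map $\xi$ is not essentially constant, and $\Gamma_0$ is ergodic on
pairs by Moore's theorem. Hence $\xi(p)\ne\xi(q)$ for almost every pair.

Let $\zeta_{C,p}$ be the image of $\nu_C$ under $Z\mapsto Z(\bar p)$. For given
$C$ this is defined for all but countably many $p$, since a singular $Z$ has only
one kernel line. Apply the claim to $(\zeta_{C,p}+\eta_p+\eta_q)/3$. It shows
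that $\zeta_{C,p}$ is supported on $\{\xi(p),\xi(q)\}$, and varying $q$ gives
$\zeta_{C,p}=\eta_p$. By Fubini's theorem, for almost every $C$ there is a matrix
$Z$ with
$$\xi(p)=Z(\bar p)\quad\text{for almost every }p\in C.$$
It is invertible, because $\xi$ is not constant on $C$. If $S_0$ is a circle,
equivariance now gives $\rho(\gamma)=Z\bar\gamma Z^{-1}$.

If $S_0$ is the sphere, we have shown that $\xi$ preserves the cross ratio of
almost every concyclic quadruple. Move a typical point and its image to $\infty$.
Then $\xi$ preserves the ratio of almost every collinear triple. For typical
points $p,q,r,s$, the lines $pq$ and $rs$ meet at a point $w$, and the triples
$(p,q,w)$ and $(w,r,s)$ are typical. So $\xi(s)$ is the value at $s$ of the real
affine map agreeing with $\xi$ at $p,q,r$. Thus $\xi$ is affine almost
everywhere. It takes some circle onto a circle, so it is a similarity, possibly
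reversing orientation. The conclusion follows from equivariance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{persist}]
Let $\rho_k:\Gamma\to\Gamma_k<G$ be the holonomy of $O(n(k))$, with $\rho_k$
tending to the inclusion. Choose a geodesic surface $S_k$ in $O(n(k))$, with group
$\Delta_k=\Gamma_k\cap g_kHg_k^{-1}$. It determines an $H$-invariant probability
measure on $\Gamma_k\backslash G$. Lift this to a Radon measure $m_k$ on $G$. By
geometric convergence, after passing to a subsequence, $m_k$ tends to a measure
$m_\infty$ which is left $\Gamma$-invariant and right $H$-invariant, and has mass
at most one on $\Gamma\backslash G$.

We check that $m_\infty\ne0$. Choose neighborhoods of the cusps and the surgery
cores whose lifts are horoballs and tubes at mutual distance at least $2$, and
whose complements are covered by a fixed compact subset of $\H^3$. Each component
of their preimage in $S_k$ is a quotient of a compact convex set, a horodisc, or
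a strip about a geodesic. In each case its area is at most its perimeter, and
hence at most the area of its outer collar of width $1$. These collars are
disjoint and lie outside the chosen neighborhoods. So at least half the area of
$S_k$ lies outside them, and $m_\infty\ne0$.

By Ratner's theorem \cite{Ra}, an ergodic $H$-invariant probability measure on
$\Gamma\backslash G$ is Haar measure or comes from one of the countably many
geodesic surfaces. So the measure on $G/H$ defined by $m_\infty$ is either in the
Lebesgue class, or has an atom at the circle of a geodesic surface.

Take any $\chi$ as in Lemma~\ref{galois}, the character of a representation
$\rho$. After conjugation, $\theta_k=\sigma_k\rho_k$ tends to $\rho$, and
$\theta'_k=\sigma_k\bar\rho_k$ tends to the complex conjugate of the inclusion.
Both factor through $\Gamma_k$, which therefore acts on $\P^3$ by
$Z\mapsto\theta_k(\gamma)Z\theta'_k(\gamma)^{-1}$. On $\Delta_k$, complex
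conjugation agrees with conjugation by a matrix. Applying $\sigma_k$ to this
identity shows that $\Delta_k$ fixes a point $Z_k\in\P^3$.

The $\Gamma_k$-translates of $g_kH\times\{Z_k\}$ carry a measure on
$G\times\P^3$ which projects to $m_k$ and is invariant under $\Gamma_k$ and $H$.
Since $\P^3$ is compact, a subsequence converges to a measure over $m_\infty$,
invariant under $\Gamma$ and $H$. Disintegrating it over $G/H$ gives an
equivariant family $\nu_C$.

In the Lebesgue case, Lemma~\ref{circles} makes $\rho(\lambda_1)$ parabolic. This
is false if we choose $t_1(\chi)<2$. So there is an atom, with stabilizer
$\Delta$, which does not depend on $\chi$. For $\chi$ close to $\chi_0$ the group
$\rho(\Delta)$ is non-elementary, and Lemma~\ref{circles} gives
$\tr^2\rho(\gamma)=\tr^2\gamma$ for all $\gamma\in\Delta$. Thus the holomorphic
function $\tr^2\gamma$ is constant on a real box $t\in[2-\epsilon,2]^m$. It is
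therefore constant on $X$.
\end{proof}

\section{Knots with forced symmetry}
\subsection{The equilateral tessellation}

Let $\omega=e^{2\pi i/3}$ and $\Lambda=PSL(2,\Z[\omega])$. This is the rotation
subgroup of the reflection group of the tetrahedron lying above the unit
hemisphere and over the triangle with vertices $0,e^{\pm\pi i/6}/\sqrt3$. Remove
a small cusp neighborhood from $\H^3/\Lambda$ to get a compact orbifold $Q$. It is
a ball with boundary $S^2(3,3,3)$, and its singular set is the $1$-skeleton of a
tetrahedron with one vertex cut off. By Riley \cite{Ri},
$$x=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
y=\begin{pmatrix}1&0\\-\omega&1\end{pmatrix}$$
generate a subgroup of index $12$, which is the group of the figure eight knot
$K$, with $x$ and $y$ as meridians. So the exterior $M$ of $K$ covers $Q$ with
degree $12$. A tilde will denote preimage in $M$.

Let $W$ be a regular neighborhood of $\partial Q$ and the singular set. Its inner
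boundary $\partial_+W$ has genus $3$, and its complement is a handlebody. The
preimage $\wt W$ is a compression body. Let $\widehat W=\wt W\cup N(K)\subset S^3$.

\begin{lem}\label{curve}
There is a simple closed curve $\alpha$ on $\partial_+W$, loxodromic in
$\Lambda$, such that some component of $\wt\alpha$ maps to $\alpha$ with degree
one and bounds a disc in $\widehat W$.
\end{lem}

\begin{proof}
Let $e$ be the geodesic from $0$ to $\infty$. Its stabilizer is generated by
$z\mapsto\omega z$ and $\iota(z)=-1/z$. Its translates are disjoint, and those
ending at $\infty$ lie over $\Z[\omega]$. Take the $\Lambda$-orbit of a small
horoball at $\infty$ and a thin tube about $e$. The boundary of the union consists
of horospheres with holes, joined by cylinders. Adding a much thinner neighborhood
of the rest of the singular set gives the preimage of $W$.

On the horosphere at $\infty$, draw the edges of the equilateral tessellation with
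vertices $\Z[\omega]$, outside the holes. On the cylinder about $e$, use as
coordinates $\theta=\arg z$ and the logarithm $s\in[-s_0,s_0]$ of the Euclidean
distance from $0$. Then $\iota(\theta,s)=(\pi-\theta,-s)$. Draw the six helices
$$\theta=\frac{j\pi}3+\frac\pi6\Big(1-\frac s{s_0}\Big),\qquad j\in\Z/6\Z.$$
The stabilizer of $e$ permutes them, and their ends match the ends of the edges.
Translating by $\Lambda$ gives an invariant system of disjoint lines.

Follow the line through the edge $[0,1]$. It enters the cylinder about $x(e)$ at
$\theta=\pi$ and leaves at $\theta=4\pi/3$. Next it runs along the edge
$x\iota[0,-\omega]$. Since $y(z)=\iota(\iota(z)+\omega)$, it then enters the
cylinder about $xy^{-1}(e)$ at $\theta=\pi/3$. It leaves at $\theta=0$, and
continues along $xy^{-1}[0,1]$. So the line is invariant under $xy^{-1}$, which
is loxodromic of trace $2+\omega$.

In $M$, the two edges close up across their holes to two meridians of $K$, one at
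each end of the image of $e$. The two helices lie opposite each other on the tube
about this arc. Two meridian discs, joined by a twisted band inside the tube, form
a disc in $\widehat W$ bounded by the image of the line.

The helices meet axes of order two. To avoid them, take a thin invariant
neighborhood of the system of lines, and let $\alpha$ be the image of one side of
our line. The stabilizer of that side acts freely on it, so is infinite cyclic.
The element $xy^{-1}$ advances it by two edges, and so is a generator or the square
of one. A square root would have $\tr^2=2\pm(2+\omega)$, which is $4+\omega$ or
$-\omega$. Neither is a square in $\Z[\omega]$, as the first has norm $13$ and the
second has order $6$. So the degree is one.
\end{proof}

\subsection{Brunnian regluing}

Only one lift of $\alpha$ is known to bound a disc. We now make this suffice for
all twelve sheets. Call that lift {\em good}, and likewise the corresponding lift
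of any parallel copy of $\alpha$. Let $N$ be the order of the permutation of the
sheets induced by $\alpha$, and take $r=12N$ parallel copies
$\alpha_1,\dots,\alpha_r$.

Choose a base point $b\in\partial_+W$, with lifts $b_1,\dots,b_{12}$. For each
$i$, project a path in $\partial_+\wt W$ from $b_i$ to the good lift of $\alpha$.
Along this path run a block of $N$ arcs from $b$ to $N$ of the $\alpha_j$, so that
each $\alpha_j$ receives one arc. The arcs of a block are to leave $b$
consecutively, and all arcs are to arrive from the same side.

Wherever an arc crosses an arc or some $\alpha_j$, add a small trivial $1$-handle
to $W$ and pass the arc over it. Add one more trivial handle across each
$\alpha_j$, and a {\em spare} handle away from everything else. This gives a
splitting
$$Q=A\cup_\Sigma B,$$
where $A$ is $W$ with the handles attached and $B$ is a handlebody. The surface
$\Sigma'$ obtained by cutting $\Sigma$ along the $\alpha_j$ is connected and has
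positive genus. Put $\widehat A=\wt A\cup N(K)$.

Let $\cG$ be the group of mapping classes of $\Sigma$ having a lift to
$\wt\Sigma$ that extends over $\widehat A$. If $\wt f$ is such a lift of $f$, then
$\widehat A\cup_{\wt f}\wt B\cong S^3$. Consequently
\begin{equation}\label{cover}
\text{for }f\in\cG,\text{ the orbifold }A\cup_fB\text{ is $12$-fold covered by a knot exterior.}
\end{equation}

Write $T_c$ for the Dehn twist about $c$. Any two of the $\alpha_j$ cobound an
annulus in $A$, and the $N$th power of the twist along this annulus lifts to twists
along annuli in $\wt A$. Therefore
\begin{equation}\label{annulus}
\prod_j T_{\alpha_j}^{n_j}\in\cG\quad\text{if all }n_j\in N\Z\text{ and }\sum_j n_j=0.
\end{equation}

Let $\cM$ consist of those mapping classes of $\Sigma'$, relative to the boundary,
which lift to $\wt\Sigma'$ fixing the boundary pointwise. This subgroup has finite
index, and the lift is unique. Cap off both sides of every good curve by discs, and
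let $\cN\lhd\cM$ be the kernel of the resulting homomorphism to the mapping class
group of the capped surface.

\begin{lem}\label{brunn}
The image of $\cN$ in the mapping class group of $\Sigma$ lies in $\cG$, and $\cN$
contains a pseudo-Anosov class of $\Sigma'$.
\end{lem}

\begin{proof}
Cut $\widehat A$ along disjoint discs bounded by the good curves. The capped
surface lies in the boundary of the result. On it, the lift of an element of $\cN$
is isotopic to the identity, so it extends over a collar. The extension is the
identity on the caps, and the discs can be glued back.

A neighborhood in $\Sigma'$ of the arcs and the boundary circles they reach is a
disc with $r$ holes. Surround the $i$th block of holes by a curve $\gamma_i$, and
let $\Pi$ be the disc with $12$ holes outside these curves. Each $\gamma_i$ is a
conjugate of $\alpha^{N}$ in $\Lambda$, so $\Pi$ lifts to twelve disjoint copies of
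itself. In the copy through $b_i$, the lift of $\gamma_i$ surrounds $N$ holes, all
of them good. After capping, it bounds a disc.

Take a nontrivial Brunnian pure braid on $12$ strands, that is, one which becomes
trivial when any strand is erased. An iterated commutator of standard generators
will do. It acts on $\Pi$ by moving the holes without rotating them. It belongs to
$\cN$, because its $i$th lift becomes trivial when $\gamma_i$ is capped. No power
of it is a product of boundary twists.

So, modulo boundary twists, $\cN$ is an infinite normal subgroup of a finite index
subgroup of the mapping class group. Such a subgroup preserves no system of
curves, and any infinite subgroup with this property contains a pseudo-Anosov
class \cite{Iv}.
\end{proof}

\subsection{Avoiding discs}

Choose a pants decomposition $\cP$ of $\Sigma'$ in which no curve separates
$\Sigma'$. The spare handle carries two curves in $\Sigma'$ which meet once and
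bound discs in $A$ and $B$ respectively. We may assume that every curve of $\cP$
has nonzero algebraic intersection with both. Indeed, if one of these numbers
vanishes, choose a curve of $\Sigma'$ having nonzero algebraic intersection with
the two curves involved. A large twist about it, applied to $\cP$, makes that
number nonzero and makes no other number vanish.

Intersection with the two discs defines homomorphisms from $\pi_1(A)$ and
$\pi_1(B)$ to $\Z$. Also $\pi_1(\partial Q)$ is generated by torsion, and $\alpha$
is loxodromic. Hence each curve of the pants decomposition
$\cP^+=\cP\cup\bigcup\alpha_j$ of $\Sigma$ has infinite order in $\pi_1(A)$ and
$\pi_1(B)$, and has no nontrivial power conjugate into $\pi_1(\partial Q)$.

Call an essential simple closed curve on $\wt\Sigma$ a {\em disc curve} if it
bounds a disc in $\wt A$ or $\wt B$. The next proof combines Whitehead's wave
argument with the limiting argument of Kobayashi and Hempel (see \cite{He}).

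\begin{lem}\label{far}
There is $g\in\cG$ such that no essential simple closed curve on $\wt\Sigma$ is
disjoint from both a disc curve and the preimage of $g(\alpha_1)$.
\end{lem}

\begin{proof}
Every disc curve meets $\wt\cP^+$. Otherwise some pair of pants would fail to be
$\pi_1$-injective in $A$ or $B$. By the equivariant loop theorem \cite{MY}, one of
its cuffs would then have finite order.

Consider the systems of disjoint essential discs cutting $\wt A$ into balls and a
collar of $\partial M$. Choose one, $E$, that meets $\wt\cP^+$ as few times as
possible and, subject to this, has as many discs as possible. Every component of
$\wt\cP^+$ meets $E$. Say that a measured lamination {\em blocks} $\wt A$ if, when
cut along $\partial E$, it contains an arc parallel to each arc of $\wt\cP^+$. This
is an open condition in $\mathcal{PML}(\wt\Sigma)$.

The boundary of a disc in $\wt A$ cannot block $\wt A$. If it did, put the disc in
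minimal position with respect to $E$ and take an outermost subdisc. This meets the
cut surface in an essential arc, disjoint from parallel copies of all the arcs of
$\wt\cP^+$. So it can be moved off $\wt\cP^+$. Surgery along the subdisc replaces
one disc of $E$ by two essential discs, without increasing the intersection with
$\wt\cP^+$. The new system still cuts $\wt A$ into balls and a collar, contrary to
the choice of $E$. The same definition and argument apply to $\wt B$.

Next, $\cG$ contains a pseudo-Anosov class of $\Sigma$. By Lemma~\ref{brunn}, a
curve with finite orbit must be some $\alpha_j$. Discs with at most one cone point
cut $A$ into a collar of $\partial Q$ and pieces with finite group. Being
loxodromic, $\alpha_j$ crosses one of these discs essentially, and a power of the
twist about that disc lies in $\cG$. So no curve has finite orbit, and \cite{Iv}
applies. Let $\ell$ be the attracting lamination of a pseudo-Anosov element of
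$\cG$. Its translates under $\cG$ are again of this kind.

If $\beta\in\cN$ is pseudo-Anosov on $\Sigma'$, then $\beta^k(\ell)$ tends
projectively to the attracting lamination of $\beta$. Conjugating $\beta$ by a
large multitwist about $\cP$ belonging to $\cM$, we can bring the latter as close
as we like to $\cP$ with positive weights. So some translate of $\ell$ twists as
much as we like about every curve of $\cP$. Now apply a multitwist (\ref{annulus})
with all exponents large. This creates large twisting about every $\alpha_j$. It
does not change the twisting about the curves of $\cP$, measured against
transversals in $\Sigma'$. The resulting lamination has leaves following each curve
of $\cP^+$ for many turns, so its preimage blocks both $\wt A$ and $\wt B$.

Thus there is a pseudo-Anosov $\phi\in\cG$ whose lifted attracting lamination
$\wt\ell_\phi$ is not a limit of disc curves. It is filling and uniquely ergodic,
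since $\phi$ lifts to a pseudo-Anosov map. Suppose that for infinitely many $k$ some
curve $a_k$ misses both the preimage of $\phi^k(\alpha_1)$ and a disc curve $d_k$.
By continuity of intersection number, $a_k\to\wt\ell_\phi$, and then
$d_k\to\wt\ell_\phi$. This is a contradiction, so $g=\phi^k$ works for large $k$.
\end{proof}

\subsection{A cusp isolated, and no surface}

\begin{exa}
Choose $\beta\in\cN$ such that $\cP$ and $\beta\cP$ together fill $\Sigma'$, and
take $g$ from Lemma~\ref{far}. In a collar of $\Sigma$, place the curves of $g\cP$,
$g\beta\cP$ and $g\beta^2\cP$ on three successive levels. Remove thin neighborhoods
of them, and neighborhoods of the $g(\alpha_j)$ which extend through all three
levels. Call the resulting orbifold $O$.

It has one $(3,3,3)$ boundary component and torus boundary components
$c_1,\dots,c_m$. On $c_j$ let $\mu_j$ be the meridian of the removed curve and
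$\lambda_j$ the longitude given by the level surface, oriented consistently. What
remains of the three levels is a union $F$ of pairs of pants. It cuts $O$ into
copies of $A$ and $B$ and two copies of $\Sigma'\times I$. The three cuffs of each
pair of pants lie on distinct tori, since no curve of $\cP$ separates $\Sigma'$.
\end{exa}

\begin{lem}\label{hyp}
The interior of $O$ is hyperbolic of finite volume.
\end{lem}

\begin{proof}
We work in the manifold $\wt O$. The surface $\wt F$ is incompressible in the
product pieces, and by Lemma~\ref{far} it is incompressible in $\wt A$ and $\wt B$.
The pieces are irreducible, so $\wt O$ is irreducible.

An incompressible annulus in a piece, with boundary on $\wt F$, is boundary
parallel in that piece. In $\wt A$ or $\wt B$, a boundary compression would
otherwise give a disc curve disjoint from the annulus, against Lemma~\ref{far}. In
a product piece, the only other possibility is a vertical annulus over a
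nonperipheral curve, and this is excluded because $\cP$ and $\beta\cP$ fill.

Put an incompressible torus in minimal position with respect to $\wt F$. If it
misses $\wt F$, it lies in $\wt A$ and is parallel to $\partial M$. Otherwise it is
cut into annuli, each parallel to an annulus in the boundary of a piece. The latter
is not contained in $\wt F$, by minimality. Since $\wt F$ has no annular
components, it contains exactly one annulus of $\partial\wt O$. These parallelisms
fit together to show that the torus is boundary parallel.

Finally, $\wt O$ is not Seifert fibered, because $\wt F$ is essential, has negative
Euler characteristic, and misses $\partial M$. So $\wt O$ is hyperbolic by
Thurston's theorem, and $O$ is hyperbolic by the orbifold theorem \cite{BLP}.
\end{proof}

\begin{lem}\label{none}
No geodesic surface in $O$ is isolated from $c_1,\dots,c_m$.
\end{lem}

\begin{proof}
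Suppose $S$ is isolated. It has no cusp on any $c_j$, since every nontrivial
element of $\pi_1(c_j)$ has nonconstant trace on $X$.

The pants of $F$ are essential, and no piece is an $I$-bundle over them, so we may
take them to be totally geodesic \cite{Ad}. All their cusps lie on the $c_j$. If
$S$ met one of them, it would do so in a closed geodesic $\gamma$. The trace of
$\gamma$ is a polynomial in the three cuff traces. This polynomial is not constant,
since $|\tr\gamma|>2$ at $\chi_0$ while $\tr\gamma=2$ at the trivial
representation. The cuff traces vary independently on $X$, so $\tr^2\gamma$ is not
constant on $X$. Hence $S$ lies in a single piece. If that piece is not $A$, then
$S$ is closed, which is impossible as those pieces have free fundamental group.

So $S$ lies in $A$. Let $d$ be the number of handles added to $W$, so that $\Sigma$
has genus $3+d$. The group $\pi_1(A)$ is the free product of a free group of rank
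$d$ and a graph of groups over the $1$-skeleton of a tetrahedron. The vertex groups
are the $(3,3,3)$ triangle group and three finite groups, and their representations
are locally rigid.

Fix the triangle group so that its three rotation axes are vertical. Each finite
vertex group can then be moved by the centralizer of the corresponding rotation.
Each of the other three edges has a stable letter, which can be multiplied by the
centralizer of its edge group. So the nearby representations of $\pi_1(A)$ lie, up
to conjugacy, in an irreducible family
$$R=(\C^*)^6\times G^d.$$
Its dimension $6+3d$ equals the number of pants curves on the level next to $A$.
Their traces vary independently on $X$, so restriction to $\pi_1(A)$ takes a
neighborhood of $\chi_0$ onto a set with interior in $R$. Thus the traces of $S$
are constant on all of $R$.

Now slide the three finite groups up their axes to a common height tending to
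infinity. The distances between their fixed points tend to zero. Choose each stable
letter to carry one of these fixed points to another, and send the free generators
to the identity. Then every generator of $\pi_1(A)$ moves a fixed point of one of
the finite groups by an amount tending to zero. So the translation length of every
element tends to zero. This is impossible for a hyperbolic element with constant
trace.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a multiple $N_0$ of $N$ such that $T_c^{N_0}\in\cM$ for all $c\in\cP$. Index
the filling coefficients by the curves from which the tori came. Let $V\subset\R^m$
be the subspace defined by
$$n_c+n_{\beta c}+n_{\beta^2c}=0\quad(c\in\cP),\qquad \sum_jn_{\alpha_j}=0,$$
and let $n\in V\cap N_0\Z^m$.

Surgery on a curve in a level surface changes the gluing by a power of its Dehn
twist. So $O(n)=A\cup_{gfg^{-1}}B$, where $f$ is the product of a multitwist
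(\ref{annulus}) and multitwists about $\cP$, $\beta\cP$ and $\beta^2\cP$. In
$\cM/\cN$ the element $\beta$ is trivial, and
$T_{\beta c}=\beta T_c\beta^{-1}$. The product of the last three multitwists
therefore lies in $\cN$. Hence $gfg^{-1}\in\cG$, and by (\ref{cover}) the orbifold
$O(n)$ is covered by the exterior of a knot $K_n\subset S^3$.

When all the $|n_j|$ are large, $O(n)$ is hyperbolic, and so is $K_n$. The
surgeries have left the $(3,3,3)$ cusp in place. An order three rotation of this
cusp commensurates the knot group. It does not normalize the knot group, because a
symmetry of a knot complement preserves the longitude up to sign. So it is a hidden
symmetry, as in \cite[Proposition 9.1]{NR92}.

It remains to find a generic sequence. Each equation defining $V$ involves at least
three variables, and different equations involve different variables. So the
coordinates $w_j$ on $V$ are nonzero and pairwise nonproportional. The functions
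$1/w_j$ are therefore linearly independent, and so are the functions $1/w_j^2$.
Avoiding countably many proper algebraic subsets, choose $w\in V$ for which each of
the lists
$$\Big(\frac1{w_j}\Big)_j\qquad\text{and}\qquad
\Big(\frac{\operatorname{Im}\tau_j(\chi_0)}{w_j^2}\Big)_j$$
is linearly independent over $\Q$. Take $n(k)=kw+O(1)$ in the lattice
$V\cap N_0\Z^m$. By (\ref{fill}),
$$k\operatorname{Im}v_j\to\frac{2\pi}{w_j},\qquad
k^2\operatorname{Re}v_j\to\frac{2\pi\operatorname{Im}\tau_j(\chi_0)}{w_j^2}.$$
If $\sum(a_jv_j+b_j\bar v_j)=0$ for infinitely many $k$, its imaginary and real
parts give $a-b=0$ and $a+b=0$. So the sequence is generic, as is every subsequence.

By Theorem~\ref{persist} and Lemma~\ref{none}, only finitely many $O(n(k))$ contain
a geodesic surface. The same holds for their covers $S^3-K_{n(k)}$. These contain
closed geodesics of length tending to zero, so infinitely many of the knots are
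distinct. Finally, a mirror of a reflection orbifold would lift to a geodesic
surface.
\end{proof}

The argument is not effective, and it does not single out a particular knot. It
also uses the form of the slopes $\mu_j+n_j\lambda_j$, which makes one fixed
eigenvalue on each cusp have small height. Does Theorem~\ref{persist} hold for
every sequence of distinct slopes on a single cusp?

\end{document}
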